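\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\title{Reductions of critical orbits of rational functions}
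\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\dots,f_N$ be rational functions of degree at least $2$ over a number field $K$. We prove that, for a positive proportion of the primes of $K$, no non-periodic critical point of any $f_i$ has periodic reduction. This removes the restriction to one wandering critical point in a theorem of Benedetto, Ghioca, Hutz, Kurlberg, Scanlon and Tucker (2013).
We deduce the uniform dynamical Mordell--Lang conjecture of Bell, Ghioca and Satriano for the product of an \'etale map with arbitrary rational functions.
If the $f_i$ have no periodic critical points, we bound the number of isolated return times of $f_1\times\dots\times f_N$ uniformly over all starting points of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Critical points with periodic reduction}

Let $f$ be a rational function of degree at least $2$ over a number field $K$, and let $c$ be a critical point of $f$ which is not periodic. Modulo a prime $\p$ of good reduction the orbit of $c$ is finite, and the reduction of $c$ may be periodic. When this happens $f$ has a $\p$-adic attracting cycle. Skolem's method, which interpolates an orbit by $\p$-adic analytic functions of the time, does not apply to the orbits attracted to that cycle. We study the following problem: given finitely many rational functions, is there a prime at which this happens for none of their critical points?

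\subsection{History of the problem}

A point $c$ cannot be periodic modulo a large prime if the Frobenius element has no fixed point in $f^{-n}(c)$. Following Odoni \cite{Odoni}, one can therefore bound the density of the bad primes when the Galois groups of the iterates are known to be large. Jones \cite{Jones} proved in this way that the density is zero for the wandering critical points of $x^2+a$ with $a\in\Z$, and Juul \cite{Juul} treated further families of polynomials. Such information on the Galois groups is not available for arbitrary $f$. Moreover, the density need not be zero: the polynomial $x^3+1$ permutes $\mathbb F_p$ whenever $p\equiv 2\pmod 3$.

The problem for several functions arises in the work of Benedetto, Ghioca, Kurlberg and Tucker \cite{BGKT} on split maps $f_1\times\dots\times f_N$. With Hutz and Scanlon, they proved without hypotheses on Galois groups that wandering orbits avoid finitely many preperiodic points, and \emph{one} further point, modulo a positive proportion of the primes \cite[Theorem 3.1]{BGHKST}. This solves the problem when the $f_i$ have at most one wandering critical point in total, see \cite[Theorem 4.2]{BGHKST}.

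The motivation is the dynamical Mordell--Lang conjecture. It predicts that, in characteristic zero, the times at which an orbit visits a subvariety form a finite union of points and arithmetic progressions. It holds for \'etale maps by Bell, Ghioca and Tucker \cite{BGT}; for recent work on split maps see \cite{XYZ, Zhang}. According to \cite[Section 1.1]{GmA}, Mishra has now proved it for all endomorphisms of products of smooth projective curves. We have not seen that proof and cannot compare methods, and we claim no novelty for the qualitative conjecture for split maps.

Bell, Ghioca and Satriano proposed a uniform version \cite[Conjecture 1.2]{BGS}: if an orbit visits each fibre of a morphism only finitely many times, then the number of visits is bounded independently of the fibre. They proved this for \'etale maps \cite[Theorem 1.1]{BGS}.

\subsection{The avoidance theorem}

The problem above always has a positive answer:

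\begin{thm}\label{thm-critical}
Let $K$ be a number field and let $f_1,\dots,f_N\in K(x)$ have degree at least $2$. Consider the primes of $K$ at which every $f_i$ has good reduction and no non-periodic critical point of any $f_i$ has periodic reduction. This set has positive lower density.
\end{thm}

For instance, take finitely many polynomials $x^{d_i}+a_i\in\Q[x]$ with $d_i\geqslant2$ for which $0$ is not periodic. Then a positive proportion of the primes divide no term of any of the sequences $a_i,\ a_i^{d_i}+a_i,\dots$. We also obtain the following extension of \cite[Theorem 3.1]{BGHKST}, in which critical points are allowed in any number:

\begin{thm}\label{thm-avoid}
Let $K$ and $f_1,\dots,f_N$ be as above. Let $\cA_i,\cT_i\subset\PP^1(K)$ be finite sets such that the $f_i$-orbits of the points of $\cT_i$ do not meet $\cA_i$. Suppose that, with at most one exceptional pair $(i,c)$, every $c\in\cA_i$ is critical or preperiodic for $f_i$. Then the set of primes $\p$ such that
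\[
f_i^t(\alpha)\not\equiv c \pmod \p\qquad\text{for all $i$, all $\alpha\in\cT_i$, all $c\in\cA_i$ and all $t\geqslant 0$}
\]
has positive lower density.
\end{thm}

As in \cite{BGHKST}, we construct at an auxiliary prime $\rr$ one automorphism which fixes no branch of any of the preimage trees, and then apply the Chebotarev theorem. In \cite{BGHKST} all the points must have non-periodic reduction at $\rr$, which is the reason for the restriction to one wandering point. We observe that a critical point imposes no condition on $\rr$. If its reduction is periodic, then the only branches that a lift of Frobenius can fix form, to first order, a Kummer tower over a non-unit. Tame inertia acts on this tower by translations, so a suitable lift of a power of Frobenius fixes none of them.

\subsection{Uniform bounds for return times}

Let $\Omega$ be an algebraically closed field of characteristic zero. A closed subset of $\PP^M(\Omega)$ has \emph{complexity at most $D$} if it is the common zero set of some forms of degree at most $D$.

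\begin{defi}\label{defi-uniform}
A sequence $(x_n)_{n\geqslant0}$ in $\PP^M(\Omega)$ is \emph{uniformly Mordell--Lang} if there are integers $k\geqslant1$, $n_0\geqslant0$ and a function $B(D)$ with the following property. For every $V$ of complexity at most $D$, the return set $\{n: x_n\in V\}$ is the union of at most $B(D)$ integers and of some of the progressions $j+k\N$ with $n_0\leqslant j<n_0+k$.
\end{defi}

\begin{thm}\label{thm-uniform}
Let $g$ be an \'etale endomorphism of a quasi-projective variety $X$ over $\Omega$, and let $f_1,\dots,f_N$ be arbitrary endomorphisms of $\PP^1_\Omega$. In any projective embedding of $X\times(\PP^1)^N$, every orbit of $g\times f_1\times\dots\times f_N$ is uniformly Mordell--Lang. In particular, the conjecture of Bell, Ghioca and Satriano holds for this map.
\end{thm}

\subsection{Uniformity in the starting point}

The primes of Theorem \ref{thm-critical} depend only on the maps, so they can serve for many orbits at once. We use the Segre embedding of $(\PP^1)^N$ and fix an inclusion $\overline K\subset\C$.

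\begin{thm}\label{thm-start}
Let $K$ be a number field, let $f_1,\dots,f_N\in K(x)$ have degree at least $2$, and set $\Phi:=f_1\times\dots\times f_N$. Suppose that no $f_i$ has a periodic critical point. For all $\delta,D\geqslant1$ there is an integer $B$ with the following property. If $\alpha\in(\PP^1)^N(\overline K)$ satisfies $[K(\alpha):K]\leqslant\delta$ and $V$ is a closed set over $\C$ of complexity at most $D$, then $\{n:\Phi^n(\alpha)\in V\}$ is the union of at most $B$ integers and of at most $B$ arithmetic progressions of difference at most $B$.

The same holds if the $f_i$ are polynomials with no periodic critical point other than $\infty$ and the coordinates of $\alpha$ are algebraic integers.
\end{thm}

\subsection{Further results}

For arbitrary $f_i$, the bound of Theorem \ref{thm-start} depends on $\alpha$ only through its degree and a certain number of bad primes (Theorem \ref{thm-start-general}). Theorem \ref{thm-uniform} extends to skew products which are \'etale away from the critical fibres (Theorem \ref{thm-skew}). We also show that a positive proportion of the primes divide none of the non-zero multipliers of $f_1,\dots,f_N$ (Corollary \ref{cor-multipliers}).

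We do not know whether Theorem \ref{thm-avoid} holds with two exceptional points, and our method gives no formula for the bounds $B$.

\subsection{Notation}

We write $f^n$ for the $n$-th iterate of $f$, and $\N$ for the non-negative integers. A point is \emph{preperiodic} if its orbit is finite, and \emph{wandering} otherwise. Varieties are reduced but not necessarily irreducible.

A \emph{$p$-adic field} $E$ is a finite extension of $\Q_p$. It has valuation ring $\OO_E$ and residue field $k_E$, and its valuation $v$ is normalized by $v(E^\times)=\Z$ and extended to $\overline E$. Reductions of points and maps are denoted by a bar. We write $\OO_E\langle y\rangle$ for the ring of power series in the variables $y$ whose coefficients lie in $\OO_E$ and tend to $0$.

\section{Preimage trees over $p$-adic fields}\label{sect-local}

\subsection{Branches and their reductions}

A \emph{branch} of $f$ over $c$ is a sequence $(x_n)_{n\geqslant0}$ with $x_0=c$ and $f(x_{n+1})=x_n$. An inverse limit of non-empty finite sets is non-empty. Hence, if an automorphism fixes $f$ and $c$ but fixes no branch over $c$, it has no fixed point in $f^{-n}(c)$ for all large $n$.

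Let $E$ be a $p$-adic field. A rational function $f\in E(x)$ has \emph{good reduction} if it is given by two binary forms over $\OO_E$ whose resultant is a unit. We use two standard properties of such maps.
\begin{enumerate}
\item[(R1)] Reduction commutes with $f$, and it maps $f^{-1}(c)$ onto $\bar f^{-1}(\bar c)$, adding up the multiplicities. In particular, critical points reduce to critical points.
\item[(R2)] If $\deg f<p$, the Jacobian determinant of the two forms has non-zero reduction, and $f:\PP^1_{\OO_E}\to\PP^1_{\OO_E}$ is \'etale away from its zeros. In particular, every critical point of $\bar f$ is the reduction of a critical point of $f$.
\end{enumerate}

\begin{lem}\label{lem-cycle}
Let $f$ have good reduction, and let $(x_n)$ be a branch over $c$ whose reductions lie in a finite set. Then $\bar c$ is periodic. If $k$ is its period, we have $\bar x_{kj}=\bar c$ for all $j\geqslant0$.
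\end{lem}
\begin{proof}
Some value is taken by $\bar x_n$ for infinitely many $n$, and this value is periodic. Images of periodic points are periodic, so all the $\bar x_n$ are periodic. The periodic points $\bar x_{kj}$ and $\bar c$ have the same image under $\bar f^{kj}$, and $\bar f$ is injective on periodic points.
\end{proof}

\subsection{Leading terms along a critical cycle}

Consider the group of leading terms
\[
\Lambda:=\overline E^\times/\{u : v(u-1)>0\},
\]
and write $[z]$ for the class of $z$. The group $\Gal(\overline E/E)$ acts on $\Lambda$, and we denote by $\Lambda^\tau$ the subgroup fixed by $\tau$. Roots of unity of order prime to $p$ inject into $\Lambda$.

Preimage towers near a superattracting point are known to resemble Kummer towers, see for example \cite{Ingram}. We need a first-order statement of this kind for cycles which are critical only after reduction.

\begin{lem}\label{lem-leading}
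Let $f\in E(x)$ have good reduction, with $2\leqslant\deg f<p$. Let $c\in\PP^1(E)$ be a non-periodic critical point such that $\bar c$ is periodic, of period $k$. There are an integer $e\geqslant2$ prime to $p$ and a finite set $Y\subset\overline E^\times$ of elements of positive valuation with the following property. If $\tau\in\Gal(\overline E/E)$ fixes a branch $(x_n)$ over $c$ with $\bar x_{kj}=\bar c$ for all $j$, then there is $y\in Y$ such that $[y]$ is an $e^j$-th power in $\Lambda^\tau$ for every $j$.
\end{lem}
\begin{proof}
After conjugating by an element of $\PGL_2(\OO_E)$ we may suppose $c=0$. The map $g:=f^k$ has good reduction and $\bar g(0)=0$, so on the disc $v(z)>0$ it is given by a series
\[
g(z)=\sum_{i\geqslant0}a_iz^i\in\OO_E[[z]].
\]
We have $a_0\neq0$ because $c$ is not periodic. Let $e$ be the least index such that $a_e$ is a unit, so that $v(a_i)\geqslant1$ for $i<e$. Then $e$ is the local degree of $\bar g$ at $0$, which is the product of the local degrees of $\bar f$ along the cycle of $\bar c$. Each factor is less than $p$, and the factor at $\bar c$ is at least $2$ by (R1). Thus $e\geqslant2$ and $p\nmid e$.

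Let $\Delta$ be the disc $v(z)\geqslant1/e$. We have $g(\Delta)\subseteq\Delta$, and since $v(a_1)\geqslant1$ we also have
\begin{equation}\label{contraction}
v\big(g(z)-g(z')\big)\geqslant v(z-z')+1/e\qquad\text{for } z,z'\in\Delta.
\end{equation}
Take a branch as in the statement and set $z_j:=x_{kj}$. Then $v(z_j)>0$, $g(z_{j+1})=z_j$ and $z_0=0$. Suppose that $z_j\in\Delta$. The map $g^j$ sends the points $g(z_j)$ and $z_j$ of $\Delta$ to $a_0$ and $0$, so \eqref{contraction} gives $v(a_0)>j/e$. Setting $j_0:=e\,v(a_0)$, we deduce
\[
0<v(z_j)<1/e\qquad\text{for all } j\geqslant j_0.
\]
If $0<v(z)<1/e$, the term $a_ez^e$ has smaller valuation than every other term of $g(z)$. Therefore $[z_j]=[a_e][z_{j+1}]^e$ for $j\geqslant j_0$. The elements $y_j:=a_ez_j^{e-1}$ are fixed by $\tau$, and for $j\geqslant j_0$ they satisfy
\[
[y_{j+1}]^e=[a_e]\big([a_e][z_{j+1}]^e\big)^{e-1}=[y_j].
\]
So we may take $Y:=\{a_ez^{e-1} : v(z)>0,\ g^{j_0}(z)=0\}$. This finite set does not depend on the branch, and it does not contain $0$ because $c$ is not periodic.
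\end{proof}

\subsection{The choice of a lift of Frobenius}

In a Kummer tower an automorphism acts by an affine map $x\mapsto Mx+t$, and it fixes a division point exactly when $t$ lies in the image of $M-I$; see \cite[proof of Theorem 3.8]{JonesRouse} and \cite[Section 3]{LP}. We make this condition fail by using a power of Frobenius to make $M$ trivial at a deep level, and inertia to prescribe $t$.

\begin{lem}\label{lem-sigma}
Let $\delta\geqslant1$. Consider finitely many pairs $(y,e)$, where $y\in\overline E^\times$ has positive valuation and $e\geqslant2$ is prime to $p$. There is $\sigma\in\Gal(\overline E/E)$, acting on $\overline{k_E}$ as a positive power of Frobenius, with the following property. For each pair there is a power $m'$ of $e$ such that $[y]$ is not an $m'$-th power in $\Lambda^{\sigma^h}$ for any $1\leqslant h\leqslant\delta$.
\end{lem}
\begin{proof}
We may enlarge $E$ so that it contains all the $y$. Let $\pi$ be a uniformizer and $q:=\#k_E$. For each pair write $[y]=[\omega\pi^s]$ with $\omega\in\mu_{q-1}$ and $s\geqslant1$, and choose a power $m'$ of $e$ with $m'>\delta s$. Let $m$ be the product of all the integers $m'$, which is prime to $p$.

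The extension $E':=E(\mu_{m(q-1)})$ of $E$ is unramified. If $\rho^m=\pi$, then $E'(\rho)/E'$ is cyclic and totally ramified of degree $m$, so it is linearly disjoint from the maximal unramified extension of $E'$. Hence there is $\sigma\in\Gal(\overline E/E')$ which induces the Frobenius of $E'$ on $\overline{k_E}$ and satisfies $\sigma(\rho)=\zeta\rho$, where $\zeta$ is a primitive $m$-th root of unity.

Suppose that $\eta\in\Lambda$ satisfies $\eta^{m'}=[y]$. Then $\eta/[\rho^{sm/m'}]$ is the class of a unit, and hence of a root of unity $\xi$ of order prime to $p$. We have $\xi^{m'}=\omega$, so $\xi\in E'$. It follows that
\[
\sigma^h(\eta)/\eta=[\zeta^{hsm/m'}].
\]
This class is non-trivial for $1\leqslant h\leqslant\delta$, because $0<hs<m'$.
\end{proof}

\begin{prop}\label{prop-local}
Let $f_1,\dots,f_N\in E(x)$ have good reduction, with $2\leqslant\deg f_i<p$, and let $\delta\geqslant1$. Let $c_i\in\PP^1(E)$ be non-periodic for $f_i$, and suppose that each $c_i$ is critical or has non-periodic reduction. There are $\sigma\in\Gal(\overline E/E)$ and $n\geqslant1$ such that none of $\sigma,\sigma^2,\dots,\sigma^\delta$ has a fixed point in any of the sets $f_i^{-n}(c_i)$.
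\end{prop}
\begin{proof}
For each $i$ such that $\bar c_i$ is periodic, the point $c_i$ is critical, and Lemma \ref{lem-leading} provides an integer $e_i$ and a finite set $Y_i$. Apply Lemma \ref{lem-sigma} to all the pairs $(y,e_i)$ with $y\in Y_i$ to obtain $\sigma$.

Suppose that $\sigma^h$ fixes a branch of $f_i$ over $c_i$, where $1\leqslant h\leqslant\delta$. The reductions of the points of this branch are fixed by a positive power of Frobenius, so they lie in a finite set. By Lemma \ref{lem-cycle} the point $\bar c_i$ is periodic and the branch is of the kind considered in Lemma \ref{lem-leading}. The conclusion of that lemma contradicts the choice of $\sigma$. So $\sigma^h$ fixes no branch, and every large $n$ has the required property.
\end{proof}

\begin{exa}
The choice of the lift matters. Take $f=x^2+3$ and $c=0$ over $\Q_3$. Every iterate of $f$ is an Eisenstein polynomial, so every branch generates a totally ramified extension and is fixed by some lift of Frobenius. On the other hand, a lift which sends $\sqrt{-3}$ to $-\sqrt{-3}$ fixes no branch.
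\end{exa}

\section{From one prime to a positive proportion}\label{sect-global}

\subsection{Finitely generated fields}

For Theorem \ref{thm-uniform} we need more general ground fields. In this section $K$ is a finitely generated extension of $\Q$. A \emph{model} of $K$ is a subring $R$ with fraction field $K$ which is smooth and of finite type over $\Z$. Every finitely generated subring of $K$ lies in a model. To \emph{localize} $R$ means to replace it by $R[1/a]$ for some $a\neq0$. We call a set of maximal ideals of $R$ \emph{large} if it is Zariski-dense in $\Spec R$ and, when $K$ is a number field, has positive natural density. Localizing does not affect this property.

We use the Chebotarev theorem in the following form \cite[Theorem 7]{Serre}. Let $L/K$ be a finite Galois extension such that the integral closure $S$ of $R$ in $L$ is \'etale over $R$, and let $\sigma\in\Gal(L/K)$. Then the maximal ideals of $R$ lying under a maximal ideal of $S$ with Frobenius element $\sigma$ form a large set.

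The next lemma is a standard variant of Lech's embedding argument.

\begin{lem}\label{lem-embedding}
Let $\p$ be a maximal ideal of a model $R$. There are a $p$-adic field $E$ with $k_E=R/\p$ and an injective homomorphism $R\to\OO_E$ which lifts $R\to R/\p$.
\end{lem}
\begin{proof}
Let $E$ be the unramified extension of $\Q_p$ with residue field $R/\p$. After inverting an element outside $\p$, the ring $R$ is \'etale over a polynomial ring $\Z[t_1,\dots,t_r]$. The residue classes of $\OO_E$ are uncountable, so we can lift the residues of the $t_i$ to elements of $\OO_E$ that are algebraically independent over $\Q$. By Hensel's lemma the resulting injection $\Z[t_1,\dots,t_r]\to\OO_E$ extends to a lift of $R\to R/\p$. This lift is injective because $R$ is a domain algebraic over $\Z[t_1,\dots,t_r]$.
\end{proof}

\subsection{Points without preimages}

\begin{thm}\label{thm-preimages}
Let $R$ be a model of $K$ and let $\delta\geqslant1$. Let $f_1,\dots,f_N\in K(x)$ have degree at least $2$, with repetitions allowed, and let $c_i\in\PP^1(K)$ be non-periodic for $f_i$. Suppose that every $c_i$ is critical or preperiodic; if $K$ is a number field, one exception is allowed. There are an integer $n\geqslant1$ and a large set $\cP$ of maximal ideals with the following property. For $\p\in\cP$ every $f_i$ has good reduction, and no $\bar c_i$ has a preimage under $\bar f_i^{\,n}$ over an extension of $R/\p$ of degree at most $\delta$.
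\end{thm}
\begin{proof}
After localizing, we may suppose that every $f_i$ is given by forms over $R$ with unit resultant, that $c_i\in\PP^1(R)$, and that all residue characteristics exceed the degrees of the $f_i$. We may also suppose that, if $c_i$ is preperiodic, the distinct points of its orbit stay distinct modulo every maximal ideal. Such a point then has non-periodic reduction everywhere.

Choose a maximal ideal $\rr$. If there is an exceptional point, choose $\rr$ so that this point has non-periodic reduction. This is possible because a non-periodic point over a number field has non-periodic reduction at a set of primes of positive density \cite[Corollary 1.2]{BGHKST}. Embed $K$ in a $p$-adic field $E$ by applying Lemma \ref{lem-embedding} to $\rr$, and extend the embedding to $\overline K$. The hypotheses of Proposition \ref{prop-local} hold, so we obtain $\sigma$ and $n$.

Let $L/K$ be the finite Galois extension generated by the points of all the sets $f_i^{-n}(c_i)$, and restrict $\sigma$ to $L$. Localize again so that the integral closure $S$ of $R$ in $L$ is \'etale over $R$, and so that each set $f_i^{-n}(c_i)$ consists of points of $\PP^1(S)$ which stay distinct modulo every maximal ideal. Let $\cP$ be the large set given by the Chebotarev theorem for $\sigma$.

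For $\p\in\cP$ take a maximal ideal of $S$ over $\p$ with Frobenius element $\sigma$. Reduction modulo this ideal is a bijection from $f_i^{-n}(c_i)$ to $\bar f_i^{\,-n}(\bar c_i)$, and it carries the action of $\sigma$ to that of the Frobenius of $R/\p$. A preimage over the extension of degree $h\leqslant\delta$ would thus give a fixed point of $\sigma^h$, and there is none.
\end{proof}

\begin{rem}
The hypothesis on the non-critical points is used only to find one suitable prime $\rr$. So, over a number field, take any finite collection of points which have simultaneously non-periodic reduction at infinitely many primes. One can add to it any finite number of non-periodic critical points, and the conclusion of Theorem \ref{thm-preimages} holds for the enlarged collection.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm-critical}]
The set of non-periodic critical points of $f_i$ is stable under $\Gal(\overline K/K)$, so the condition on $\p$ can be tested at any one prime of $\overline K$ over $\p$. We may replace $K$ by a finite extension $K'$. Indeed, the primes of $K'$ of degree one have density $1$, each lies over a prime of $K$ of the same norm, and at most $[K':K]$ of them lie over the same prime.

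So suppose that all critical points are $K$-rational, and apply Theorem \ref{thm-preimages} with $\delta=1$ to the non-periodic ones. A periodic point over the residue field has a preimage over that field under every iterate. Hence the primes of $\cP$ are as required.
\end{proof}

\subsection{Avoiding periodic points as well}

\begin{prop}\label{prop-avoid}
Let $R$, $\delta$ and $f_1,\dots,f_N$ be as in Theorem \ref{thm-preimages}. Let $\cA_i\subset\PP^1(K)$ be finite sets of points which are critical or preperiodic for $f_i$; if $K$ is a number field, one exceptional pair $(i,c)$ is allowed. Let $Z_i$ be the union of the cycles of the periodic points of $\cA_i$, and suppose $f_i^{-1}(Z_i)\subset\PP^1(K)$. There are $n\geqslant1$ and a large set $\cP$ of maximal ideals of good reduction with the following properties.
\begin{enumerate}
\item[(i)] Let $\p\in\cP$, and let $x$ be a point of $\PP^1$ over an extension of $R/\p$ of degree at most $\delta$. If $\bar f_i^{\,t}(x)\in\bar\cA_i$ for some $t\geqslant n$, then $\bar f_i^{\,n}(x)\in\bar Z_i$.
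\item[(ii)] Let $\alpha\in\PP^1(K)$ have an $f_i$-orbit which does not meet $\cA_i$. For all $\p\in\cP$ outside a proper closed subset of $\Spec R$, the orbit of $\bar\alpha$ does not meet $\bar\cA_i$.
\end{enumerate}
\end{prop}
\begin{proof}
The points of $f_i^{-1}(Z_i)\setminus Z_i$ are preperiodic and not periodic. Apply Theorem \ref{thm-preimages} to these points and to the non-periodic points of the sets $\cA_i$.

(i) The point $\bar f_i^{\,t}(x)$ has the preimage $\bar f_i^{\,t-n}(x)$ under $\bar f_i^{\,n}$, so it is not the reduction of a non-periodic point of $\cA_i$. It therefore lies in $\bar Z_i$. Let $t'$ be the least integer with $\bar f_i^{\,t'}(x)\in\bar Z_i$. If $t'>n$, then by (R1) the point $\bar f_i^{\,t'-1}(x)$ is the reduction of a point of $f_i^{-1}(Z_i)\setminus Z_i$, and it has a preimage under $\bar f_i^{\,n}$ over the field of definition of $x$. This is impossible. So $t'\leqslant n$, and we conclude because $\bar Z_i$ is stable under $\bar f_i$.

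(ii) The orbit of $\alpha$ does not meet $Z_i$, since otherwise it would meet $\cA_i$. Outside a proper closed subset of $\Spec R$, none of the points $f_i^t(\alpha)$ with $t\leqslant n$ is congruent to a point of $\cA_i\cup Z_i$. The times $t\geqslant n$ are then excluded by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-avoid}]
As in the proof of Theorem \ref{thm-critical} we may extend $K$, so we may suppose that the sets $f_i^{-1}(Z_i)$ are $K$-rational. Now apply Proposition \ref{prop-avoid}(ii) to the finitely many points of the sets $\cT_i$.
\end{proof}

\subsection{Multipliers}

The multiplier of a point $x$ of period $k$ is the derivative of $f^k$ at $x$.

\begin{cor}\label{cor-multipliers}
Let $K$ be a number field and let $f_1,\dots,f_N\in K(x)$ have degree at least $2$. For a set of primes $\p$ of positive lower density, every non-zero multiplier of a periodic point of any $f_i$ is a unit at all primes over $\p$.
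\end{cor}
\begin{proof}
Take $\p$ as in Theorem \ref{thm-critical}, with residue characteristic larger than all the degrees, and fix an extension $v$ of its valuation to $\overline K$. Let $x$ be a point of period $k$ for $f=f_i$, with multiplier $\lambda$. By good reduction we have $v(\lambda)\geqslant0$. Suppose that $v(\lambda)>0$. Then the cycle of $\bar x$ contains a critical point of $\bar f$. By (R2), after replacing $x$ by another point of its cycle, we have $\bar x=\bar c$ for a critical point $c$ of $f$. The choice of $\p$ implies that $c$ is periodic.

In an integral coordinate centred at $x$ we have $f^k(z)=\lambda z+a_2z^2+\cdots$ with integral coefficients. Thus $v(f^k(z))>v(z)$ whenever $z\neq0$ and $v(z)>0$, and $x$ is the only periodic point of its residue disc. We deduce $x=c$ and $\lambda=0$.
\end{proof}

\section{Uniform $p$-adic interpolation}\label{sect-interpolation}

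In this section $E$ is a $p$-adic field, $\OO:=\OO_E$, and $\pi$ is a uniformizer. The arguments follow the treatment of \'etale maps in \cite{BGT, BGS}. We give them in full because we need uniformity in the starting point as well as in the target.

\subsection{Zeros in analytic families}

Strassman's theorem states that a non-zero series $\sum c_jt^j\in\OO\langle t\rangle$ has at most $B$ zeros in $\OO$ if the minimum of $v(c_j)$ is not attained for any $j>B$. The following consequence is well known, compare \cite{DvdD}.

\begin{lem}\label{lem-strassman}
Let $G\in\OO\langle y_1,\dots,y_r,t\rangle$. There is an integer $B$ such that, for every $y\in\OO^r$, the series $G(y,t)\in\OO\langle t\rangle$ is zero or has at most $B$ zeros in $\OO$.
\end{lem}
\begin{proof}
Write $G=\sum_jc_jt^j$ with $c_j$ in the Noetherian ring $A:=\OO\langle y_1,\dots,y_r\rangle$, and let $I$ be the ideal generated by all the $c_j$. By the Artin--Rees lemma we have $I\cap\pi^sA\subseteq\pi I$ for some $s$. Since the $c_j$ tend to $0$, there is $B$ such that $c_j\in\pi I$ for all $j>B$. If $G(y,t)\neq0$, the minimum of $v(c_j(y))$ is therefore not attained for any $j>B$.
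\end{proof}

\subsection{Orbits in the \'etale locus}

We use the following theorem of Poonen \cite[Theorem 1]{Poonen}. If $g\in\OO\langle z_1,\dots,z_r\rangle^r$ satisfies $g(z)\equiv z\pmod{p^2}$, there is $\Theta\in\OO\langle z_1,\dots,z_r,t\rangle^r$ such that $\Theta(z,t)=g^t(z)$ for all $t\in\N$.

Let $\cU\subseteq\PP^M_\OO$ be a locally closed subscheme which is smooth over $\OO$. Let $\cU^\circ\subseteq\cU$ be open, and let $\Psi:\cU^\circ\to\cU$ be an \'etale $\OO$-morphism. We call $x\in\cU^\circ(\OO)$ \emph{regular} if its successive images under $\Psi$ all lie in $\cU^\circ(\OO)$.

\begin{prop}\label{prop-interpolation}
There are integers $k\geqslant1$, $n_0\geqslant0$ and a function $B_0(D)$ with the following property. Let $x$ be a regular point, let $F$ be a form over $E$ of degree at most $D$, and let $j\geqslant n_0$. Then $F$ vanishes at $\Psi^{j+kt}(x)$ either for all $t\in\N$ or for at most $B_0(D)$ values of $t$.
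\end{prop}
\begin{proof}
Take $n_0:=\#\cU(k_E)$. For regular $x$ and $j\geqslant n_0$, the reduction of $\Psi^j(x)$ is a periodic point $\xi\in\cU(k_E)$ whose cycle lies in $\cU^\circ$. There are finitely many such $\xi$. Fix one, of period $m$.

The completed local ring of $\cU$ at $\xi$ is isomorphic to $\OO[[u_1,\dots,u_r]]$, and the $\OO$-points reducing to $\xi$ correspond to the vectors $u\in(\pi\OO)^r$. The map $\Psi^m$ is defined and \'etale near $\xi$. It is therefore given by some $H\in\OO[[u]]^r$ with $H(0)\equiv0\pmod\pi$, whose Jacobian matrix $J$ at $0$ lies in $\GL_r(\OO)$. In the coordinates $z:=u/\pi$ it becomes
\[
h(z):=\pi^{-1}H(\pi z)\in\OO\langle z\rangle^r,\qquad h(z)\equiv\pi^{-1}H(0)+Jz\pmod\pi.
\]
An invertible affine map over a finite field has finite order, so some iterate of $h$ is congruent to the identity modulo $\pi$. If $g(z)=z+\pi^sw(z)$ with $s\geqslant1$, then $g^p(z)\equiv z+p\pi^sw(z)\pmod{\pi^{2s}}$, so $g^p$ is congruent to the identity modulo $\pi^{s+1}$. Hence some iterate of $h$ is congruent to the identity modulo $p^2$.

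Taking a common multiple, we find $k$ such that, for every $\xi$, the map $\Psi^k$ fixes $\xi$ and is given on its residue disc by a series congruent to the identity modulo $p^2$. Let $\Theta_\xi(z,t)$ be the corresponding series of Poonen's theorem.

One of the homogeneous coordinates, say $X_0$, does not vanish at $\xi$. The functions $X_i/X_0$ lie in $\OO[[u]]$, and hence in $\OO\langle z\rangle$. Consider the general form $F_a$ of a given degree $d\leqslant D$, with coefficient vector $a$. Substituting $\Theta_\xi(z,t)$ into $F_a/X_0^d$ gives a single series $G_{\xi,d}(a,z,t)\in\OO\langle a,z,t\rangle$.

Every form of degree $d$ over $E$ is a scalar multiple of some $F_a$ with $a$ integral. If $\Psi^j(x)$ reduces to $\xi$ and has coordinates $z$, this form vanishes at $\Psi^{j+kt}(x)$ exactly when $G_{\xi,d}(a,z,t)=0$. We conclude by applying Lemma \ref{lem-strassman} to the finitely many series $G_{\xi,d}$.
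\end{proof}

The target may have coefficients in a field which we have not embedded in $E$.

\begin{cor}\label{cor-return}
Let $L$ be a subfield of $\Omega$ with an embedding into $E$. Let $(x_n)$ be a sequence in $\PP^M(L)$ which, in $\PP^M(E)$, is the orbit of a regular point. Then $(x_n)$ satisfies Definition \ref{defi-uniform} with the integers $k,n_0$ of Proposition \ref{prop-interpolation} and with $B(D)=n_0+kB_0(D)$.
\end{cor}
\begin{proof}
Write a form over $\Omega$ as $\sum_l\omega_lF_l$, where the $\omega_l$ are linearly independent over $L$ and the $F_l$ are forms over $L$ of the same degree. It vanishes at a point of $\PP^M(L)$ if and only if all the $F_l$ do. So we may suppose that $V$ is defined by forms over $L$ of degree at most $D$. For each $n_0\leqslant j<n_0+k$, either all these forms vanish along the progression $j+k\N$, or one of them vanishes at no more than $B_0(D)$ of its terms.
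\end{proof}

\section{Uniformity of return times}\label{sect-return}

\subsection{Maps which are \'etale away from the critical fibres}

We prove a statement which is more general than Theorem \ref{thm-uniform}.

\begin{thm}\label{thm-skew}
Let $U\subseteq\PP^M_\Omega$ be a smooth quasi-projective variety. For $i=1,\dots,N$, let $\pi_i:U\to\PP^1$ be a morphism, let $f_i\in\Omega(x)$ have degree at least $2$, and let $\cA_i$ be a finite set of points which are critical or preperiodic for $f_i$. Set
\[
U^\circ:=U\setminus\bigcup_i\pi_i^{-1}(\cA_i),
\]
and let $\Psi:U^\circ\to U$ be an \'etale morphism with $\pi_i\circ\Psi=f_i\circ\pi_i$ for all $i$. If the orbit of $\alpha\in U^\circ(\Omega)$ stays in $U^\circ$, it is uniformly Mordell--Lang.
\end{thm}
\begin{proof}
Choose a finitely generated subfield $K\subset\Omega$ over which all the data are defined, including the points of the sets $\cA_i$ and $f_i^{-1}(Z_i)$ of Proposition \ref{prop-avoid}. By spreading out, there is a model $R$ of $K$ with the following properties:
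\begin{enumerate}
\item $U$ extends to a locally closed subscheme $\cU\subseteq\PP^M_R$ which is smooth over $R$, and $\alpha\in\cU(R)$;
\item the maps $\pi_i$ and $f_i$ extend to $R$-morphisms, and the points of $\cA_i$ extend to sections of $\PP^1_R$;
\item if $\cU^\circ$ is the complement in $\cU$ of the preimages of these sections, then $\Psi$ extends to an \'etale morphism $\cU^\circ\to\cU$ with $\pi_i\circ\Psi=f_i\circ\pi_i$.
\end{enumerate}
The $f_i$-orbit of $\pi_i(\alpha)$ does not meet $\cA_i$. By Proposition \ref{prop-avoid}(ii), there is a maximal ideal $\p$ of $R$ modulo which this remains true for every $i$. Embed $R$ in $\OO_E$ by applying Lemma \ref{lem-embedding} to $\p$, and extend scalars to $\OO_E$.

We claim that $\alpha$ is regular. Suppose that $\Psi^t(\alpha)$ is defined and lies in $\cU(\OO_E)$. Its image under $\pi_i$ is $f_i^t(\pi_i(\alpha))$, whose reduction is not in $\bar\cA_i$. So $\Psi^t(\alpha)$ lies in $\cU^\circ(\OO_E)$, and the claim follows by induction. Corollary \ref{cor-return} now applies with $L=K$.
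\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniform}]
Let $(\alpha_0,\alpha_1,\dots,\alpha_N)$ be the starting point. We may replace it by a later point of its orbit, since this affects only $n_0$ and $B(D)$. We may thus suppose, for each $i\geqslant1$, that $\alpha_i$ is either periodic, or wandering with no critical point in its orbit. The case of constant $f_i$ falls under the first alternative.

If $\alpha_i$ is periodic, replace the corresponding factor $\PP^1$ by the cycle of $\alpha_i$, which $f_i$ permutes. Absorb these finite factors into $X$, together with the factors on which $f_i$ has degree $1$. All the remaining $f_i$ then have degree at least $2$.

An \'etale endomorphism preserves both the smooth locus and the singular locus, and it restricts to an \'etale endomorphism of the latter with its reduced structure. By Noetherian induction, we may replace $X$ by a smooth, locally closed, invariant subvariety containing $\alpha_0$ on which $g$ is \'etale. Now apply Theorem \ref{thm-skew} to $U:=X\times(\PP^1)^N$, taking for $\pi_i$ the projections and for $\cA_i$ the set of critical points of $f_i$.

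For the last assertion, let $\psi$ be a morphism from the original variety to a quasi-projective variety. Its graph is cut out in the product by finitely many bihomogeneous forms, so its fibres are cut out by forms of some bounded degree $D$. A finite return set to a fibre contains no progression, and hence has at most $B(D)$ elements.
\end{proof}

\begin{exa}
Let $f_1,\dots,f_N$ be polynomials of degree at least $2$, and suppose that the orbit of $a_i\in\Omega$ contains no critical point of $f_i$. The endomorphism
\[
(x_i,y_i)_{i}\mapsto\big(f_i(x_i),\,f_i'(x_i)y_i\big)_{i}
\]
of $\mathbb A^{2N}$ is \'etale away from the critical fibres. So Theorem \ref{thm-skew} describes, uniformly in the degree, the zeros of any polynomial expression in the values $f_i^n(a_i)$ and the derivatives $(f_i^n)'(a_i)$.

The theorem also applies to $(x,y)\mapsto(f_1(x_1),\dots,f_N(x_N),A(x)y)$ for any matrix $A\in\mathrm{SL}_m(\Omega[x_1,\dots,x_N])$. For $N=1$, the qualitative conjecture for such maps is due to Ghioca and Xie \cite{GX}.
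\end{exa}

\subsection{Varying the starting point}

Let $K$ be a number field, let $f_1,\dots,f_N\in K(x)$ have degree at least $2$, and set $\Phi:=f_1\times\dots\times f_N$. Let $Z_i$ be the union of the cycles of $f_i$ which contain a critical point. Given $n\geqslant1$, put $W_i:=f_i^{-n}(Z_i)$. For $\alpha\in(\PP^1)^N(\overline K)$, let $s_n(\alpha)$ be the number of prime numbers $p$ such that some coordinate $\alpha_i\notin W_i$ is congruent to a point of $W_i$ modulo a prime of $\overline K$ over $p$. This number is finite.

\begin{thm}\label{thm-start-general}
For every $\delta\geqslant1$ there is $n\geqslant1$ such that, for all $s$ and $D$, there is an integer $B$ with the following property. Suppose that $[K(\alpha):K]\leqslant\delta$ and $s_n(\alpha)\leqslant s$, and let $V$ be a closed set over $\C$ of complexity at most $D$. Then $\{t:\Phi^t(\alpha)\in V\}$ is the union of at most $B$ integers and of at most $B$ arithmetic progressions of difference at most $B$.
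\end{thm}
\begin{proof}
Extending $K$ does not increase the degree of $\alpha$. So we may suppose that all critical points and all points of the sets $f_i^{-1}(Z_i)$ are $K$-rational. Apply Proposition \ref{prop-avoid} with $\cA_i$ the set of critical points of $f_i$, obtaining $n$ and $\cP$. After discarding finitely many primes, we may suppose that all residue characteristics in $\cP$ exceed the degrees of the $f_i$, and that the points of each $Z_i$ have distinct reductions. Fix $s+1$ primes of $\cP$ with distinct residue characteristics, and for each of them an embedding of $\overline K$ into the algebraic closure of the completion.

Let $\alpha$ be as in the statement. One of the fixed primes, say $\p$, has a residue characteristic which is not counted by $s_n(\alpha)$. The field $E:=K_\p(\alpha)$ has degree at most $\delta$ over $K_\p$. Set $I:=\{i:\alpha_i\in W_i\}$, and define over $\OO_E$
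\[
\cU:=\prod_{i\in I}Z_i\times\prod_{i\notin I}\PP^1,\qquad
\cU^\circ:=\prod_{i\in I}Z_i\times\prod_{i\notin I}(\PP^1\setminus\cA_i),
\]
where we view points as sections. By (R2), the map $\Phi:\cU^\circ\to\cU$ is \'etale.

For $i\in I$ we have $f_i^n(\alpha_i)\in Z_i$. For $i\notin I$ the reduction $\bar\alpha_i$ is not in $\bar W_i$, which equals $\bar f_i^{\,-n}(\bar Z_i)$ by (R1). Proposition \ref{prop-avoid}(i) then shows that $\bar f_i^{\,t}(\bar\alpha_i)\notin\bar\cA_i$ for all $t\geqslant n$. Hence $\Phi^n(\alpha)$ is a regular point, and Corollary \ref{cor-return} applies to its orbit with $L=K(\alpha)$ and $\Omega=\C$.

The resulting constants depend only on $D$ and on the triple $(\p,E,I)$. A $p$-adic field has finitely many extensions of degree at most $\delta$, so only finitely many triples occur. We obtain $B$ by taking the maximum of these constants and allowing for the first $n$ terms of the orbit.
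\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-start}]
In the first case all the sets $W_i$ are empty. In the second case $W_i=\{\infty\}$ for every $i$, and an algebraic integer is not congruent to $\infty$ modulo any prime. In both cases $s_n(\alpha)=0$, and we apply Theorem \ref{thm-start-general}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGS} J.~P. Bell, D.~Ghioca and M.~Satriano, \emph{Dynamical uniform bounds for fibers and a gap conjecture}, Int. Math. Res. Not. IMRN (2021); arXiv:1906.08683.

\bibitem{BGT} J.~P. Bell, D.~Ghioca and T.~J. Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.

\bibitem{BGHKST} R.~L. Benedetto, D.~Ghioca, B.~Hutz, P.~Kurlberg, T.~Scanlon and T.~J. Tucker, \emph{Periods of rational maps modulo primes}, Math. Ann. \textbf{355} (2013), 637--660. Statements are numbered as in arXiv:1107.2816.

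\bibitem{BGKT} R.~L. Benedetto, D.~Ghioca, P.~Kurlberg and T.~J. Tucker, \emph{A case of the dynamical Mordell--Lang conjecture} (with an appendix by U.~Zannier), Math. Ann. \textbf{352} (2012), 1--26.

\bibitem{DvdD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. (2) \textbf{128} (1988), 79--138.

\bibitem{GmA} \emph{Dynamical Mordell--Lang conjecture for endomorphisms of $\mathbb G_m\times\mathbb A^1$}, preprint, arXiv:2612.50237.

\bibitem{GX} D.~Ghioca and J.~Xie, \emph{The dynamical Mordell--Lang conjecture for skew-linear self-maps} (with an appendix by M.~Wibmer), Int. Math. Res. Not. IMRN (2020).

\bibitem{Ingram} P.~Ingram, \emph{Arboreal Galois representations and uniformization of polynomial dynamics}, Bull. Lond. Math. Soc. \textbf{45} (2013), 301--308.

\bibitem{Jones} R.~Jones, \emph{The density of prime divisors in the arithmetic dynamics of quadratic polynomials}, J. Lond. Math. Soc. (2) \textbf{78} (2008), 523--544.

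\bibitem{JonesRouse} R.~Jones and J.~Rouse, \emph{Galois theory of iterated endomorphisms}, Proc. Lond. Math. Soc. (3) \textbf{100} (2010), 763--794.

\bibitem{Juul} J.~Juul, \emph{Backward orbits of critical points}, arXiv:2302.11736.

\bibitem{LP} D.~Lombardo and A.~Perucca, \emph{Reductions of points on algebraic groups}, J. Inst. Math. Jussieu \textbf{20} (2021), 1637--1669.

\bibitem{Odoni} R.~W.~K. Odoni, \emph{The Galois theory of iterates and composites of polynomials}, Proc. London Math. Soc. (3) \textbf{51} (1985), 385--414.

\bibitem{Poonen} B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. \textbf{46} (2014), 525--527.

\bibitem{Serre} J.-P. Serre, \emph{Zeta and $L$ functions}, in: Arithmetical Algebraic Geometry (Purdue, 1963), Harper \& Row, New York, 1965, 82--92.

\bibitem{XYZ} J.~Xie, S.~Yang and A.~Zheng, \emph{Dynamical Mordell--Lang conjecture for split self-maps of affine curve times projective curve}, arXiv:2602.08608.

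\bibitem{Zhang} Y.~Zhang, \emph{On dynamical Mordell--Lang conjecture for split map}, arXiv:2609.07419.

\end{thebibliography}

\end{document}
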